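\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}[1]{\mathbf{#1}}
\newcommand{\ul}{\underline}
\newcommand{\lp}{{}^{\perp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
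\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\thick}{thick}

\title[Artin--Tits groups of arbitrary type]{Artin--Tits groups of arbitrary type, dual presentations, and the categorified root lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be any Coxeter group of finite rank and $c$ a Coxeter element. We prove that the Artin--Tits group $\B_W$ is canonically isomorphic to the dual Artin group of $(W,c)$. We also prove that every simple dual braid is a Mikado braid, which extends the Digne--Gobet conjecture to all types. We then compare the word length in the simple dual braids with the length defined by a baric structure on the homotopy category of projective zigzag modules. Licata and Queffelec showed that these lengths agree in type ADE. We show that they agree if and only if the noncrossing partition poset $[1,c]$ is a lattice. In that case the baric structure also detects the dual positive monoid, and the categorical action is faithful.
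\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A Coxeter group $W$ has two natural generating sets: the simple reflections, and all reflections. The first leads to the Artin--Tits group $\B_W$. The second leads, once a Coxeter element $c$ is chosen, to the dual Artin group $\B_c^\vee$, whose generators are indexed by the poset $[1,c]$ of noncrossing partitions. When $W$ is finite, the two groups coincide, $[1,c]$ is a lattice, and each presentation gives a Garside structure \cite{BKL,Bes03,BW}.

In type ADE, Licata and Queffelec \cite{LQ} recovered both structures from the action of $\B_W$ on the categorified root lattice, that is, on the homotopy category $\cK$ of graded projective modules over a zigzag algebra. For the standard structure they built on work of Brav and Thomas \cite{BT}. For the dual structure they attached to $c$ a baric structure on $\cK$, and proved that the distance by which a braid displaces it equals the word length in the simple dual braids. They also proved, in type ADE, the conjecture of Digne and Gobet \cite{DG} that simple dual braids are Mikado braids.

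Much less is known when $W$ is infinite. The first obstacle is that the dual generators have not been known to define elements of $\B_W$ at all. There is a canonical surjection $\B_W\to\B_c^\vee$, conjectured to be an isomorphism. This has been proved for free groups \cite{Bes06}, in affine type \cite{Dig06,Dig12,MS,PS}, in rank three \cite{DPS}, for certain combinations of these \cite{Res}, and most recently by O'Brien when all Coxeter labels are at least $4$ \cite{OB}. The Digne--Gobet conjecture is a theorem for all finite $W$ \cite{DG,BG,LQ}, and Gobet \cite{Gob18} has given a formula for the simple dual braids in that case. The only extension of the dual metric theorem that we know is Licata's, for free groups \cite{Lic}. The recently announced solutions of the $K(\pi,1)$ conjecture and the word problem \cite{OAI} do not go through dual presentations, and we do not use them.

The purpose of this paper is to settle these three questions for every Coxeter system of finite rank and every Coxeter element. In Theorem \ref{thm:iso} we show that
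\begin{itemize}
\item the canonical map $\B_W\to\B_c^\vee$ is an isomorphism, and
\item every simple dual braid is a Mikado braid in the sense of Dyer.
\end{itemize}
The inverse isomorphism is explicit. To lift a reflection, take a reduced word for it and give each letter the sign prescribed by the antisymmetrized Euler form.

The dual word length is therefore defined on every Artin--Tits group. So is the baric length, by the categorical action of Heng and Licata \cite{HL}. In Theorem \ref{thm:metric} we determine exactly when the theorem of Licata and Queffelec holds:
\[
\text{baric length}=\text{dual word length}\iff [1,c]\text{ is a lattice}.
\]
When $[1,c]$ is a lattice we also prove that a braid preserves $\cK_{\geq0}$ if and only if it is dual positive, and that the action is faithful. This covers all finite types, all groups of rank three, and types $\widetilde C_n$ and $\widetilde G_2$. On the other hand the two lengths differ in types $\widetilde D$ and $\widetilde E$ (Corollary \ref{cor:types}). When $[1,c]$ is not a lattice we make no claim about faithfulness, or about injectivity of the map from the dual monoid to the group.

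Both theorems are proved with quiver representations. We use Heng's quivers in fusion categories \cite{Heng}, and extend to them the description of noncrossing partitions by thick subcategories \cite{IT,IS,HK16}. Wegener \cite{Weg} has used a similar unfolding to show that each element of $[1,c]$ is a Coxeter element of a reflection subgroup. The link with braids is stability. Dana, Speyer and Thomas \cite{DST} identified stability domains of preprojective algebra modules with Reading's shards, and Defant and Williams \cite{DW} showed that shards index loops around hyperplanes. We observe that a single stability condition serves all the reflections below a given noncrossing partition. This reduces each dual braid relation to a dihedral computation.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:braids} recalls dual presentations and Mikado braids.
\item Section \ref{sec:quivers} identifies $[1,c]$ with a poset of thick subcategories and proves the two facts about stability that we need.
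\item Section \ref{sec:iso} proves the isomorphism and the Mikado property.
\item Section \ref{sec:zigzag} computes the effect of dual generators on baric slices.
\item Section \ref{sec:metric} proves the metric theorem. The main difficulty, absent in finite type, is that the baric slices of a braid can generate subcategories which correspond to no noncrossing partition.
\end{itemize}

\section{Artin--Tits groups of arbitrary type}\label{sec:braids}

\subsection{Coxeter groups and braid groups}

Let $W$ be a Coxeter group with simple reflections $s_1,\dots,s_n$ and labels $m_{ij}$, and let $c=s_1\cdots s_n$. The group $\B_W$ has generators $\sigma_i$ and the braid relations of length $m_{ij}$ for $m_{ij}<\infty$. Put $\gamma=\sigma_1\cdots\sigma_n$.

Let $V$ be the real vector space with basis $\alpha_1,\dots,\alpha_n$. Put $b_{ij}=2\cos(\pi/m_{ij})$, read as $2$ if $m_{ij}=\infty$. The Euler form is the bilinear form with
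\[
E(\alpha_i,\alpha_i)=1,\qquad E(\alpha_i,\alpha_j)=0,\qquad E(\alpha_j,\alpha_i)=-b_{ij}\qquad(i<j).
\]
We set
\[
(x,y)=E(x,y)+E(y,x),\qquad \omega_y(x)=E(x,y)-E(y,x).
\]
Then $V$ is the geometric representation of $W$, with roots $\Phi=\Phi^+\sqcup\Phi^-$ and reflections $s_\beta(x)=x-(\beta,x)\beta$. The root of a reflection means its positive root. We write $\Inv(w)=\{\beta\in\Phi^+:w^{-1}\beta\in\Phi^-\}$.

The following computation is classical.

\begin{lemma}\label{lem:cox}
If roots $\beta_1,\dots,\beta_k$ span $V$ and $E(\beta_i,\beta_j)=0$ for $i<j$, then $k=n$ and $s_{\beta_1}\cdots s_{\beta_n}=c$.
\end{lemma}

\begin{proof}
The Gram matrix is unitriangular, so $k=n$. Let $w$ be the product, let $x\in V$, and put $x'=s_{\beta_{i+1}}\cdots s_{\beta_n}x$. Then
\[
E(wx,\beta_i)=E(s_{\beta_i}x',\beta_i)=-E(\beta_i,x')=-E(\beta_i,x).
\]
Thus $E(wx,y)=-E(y,x)$ for all $x,y$. This determines $w$, and it applies to the simple roots as well.
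\end{proof}

\subsection{Dual monoids and Garside structures}\label{sub:dual}

Let $\ell$ be the word length on $W$ with respect to all reflections. A product is \emph{reduced} if $\ell$ is additive on it, and $u\leq w$ means that $w=u\cdot u^{-1}w$ is reduced. Since $\ell$ is invariant under conjugation, using right factors gives the same order. The interval $[1,c]$ is graded of height $n$, and each subinterval $[x,y]$ is isomorphic to $[1,x^{-1}y]$.

A \emph{Hurwitz move} replaces adjacent entries $(t,t')$ of a sequence of reflections by $(t',t'tt')$ or $(tt't,t)$. Any two factorizations of $c$ into $n$ reflections are related by Hurwitz moves \cite[Theorem 1.4]{IS}.

The dual monoid $\M_c$ and the dual Artin group $\B_c^\vee$ have the same presentation. The generators are the elements of $[1,c]$, and the relations are the reduced products $u\cdot v=w$ with $w\leq c$. The assignment $\sigma_i\mapsto s_i$ defines a surjective homomorphism
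\[
\psi\colon\B_W\longrightarrow\B_c^\vee,
\]
see \cite{MS} or \cite[Section 2]{OB}. The function $\ell$ extends additively to $\M_c$.

If $[1,c]$ is a lattice, then $\M_c$ is a Garside monoid, possibly with infinitely many generators. We will use the following consequences, for which see \cite[Theorem 0.5.2]{Bes03}, \cite{Dig06} and \cite[Chapter VI]{DDGKM}. Divisibility is on the left unless stated otherwise.
\begin{itemize}
\item $\M_c$ embeds in $\B_c^\vee$ and is a lattice for divisibility. The divisors of $c$ form the sublattice $[1,c]$.
\item Every element of $\B_c^\vee$ is $x^{-1}y$ with $x,y\in\M_c$ having no nontrivial common divisor.
\item Every $g\in\M_c$ has a \emph{greedy form} $u_1\cdots u_m$, in which $u_i\neq1$ is the greatest element of $[1,c]$ dividing $u_i\cdots u_m$. The number $m=m(g)$ is the least number of generators with product $g$. It is also the least $m$ such that $g$ divides $c^m$, on either side. In particular $m(g')\leq m(g)$ for a right divisor $g'$ of $g$.
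\end{itemize}

\subsection{Mikado braids and the Digne--Gobet conjecture}

Let $\theta\in V^*$ vanish on no root. For a word $w=s_{i_1}\cdots s_{i_l}$, reduced or not, put
\[
[w]_\theta=\sigma_{i_1}^{\epsilon_1}\cdots\sigma_{i_l}^{\epsilon_l},\qquad
\epsilon_j=\operatorname{sign}\theta(s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}).
\]
This depends only on $w$. Indeed, two consecutive equal letters receive opposite signs. The two sides of a braid relation produce the same $m_{ij}$ roots in opposite orders, and the sign of $\theta$ changes at most once along them. The identity to be checked is then the braid relation with some letters moved to the other side.

The definition gives
\begin{equation}\label{eq:cocycle}
[vw]_\theta=[v]_\theta\,[w]_{\theta\circ v}.
\end{equation}
A reduced word shows that $[w]_\theta$ depends only on the signs of $\theta$ on the finite set $\Inv(w)$. We use the notation whenever $\theta$ does not vanish on that set.

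The elements $[w]_\theta$ are \emph{Mikado braids} in the sense of Dyer, for the biclosed set $\{\beta\in\Phi^+:\theta(\beta)<0\}$; see \cite{Gob16}. If $W$ is finite, then $\theta=\theta_0\circ v$ with $\theta_0$ negative on $\Phi^+$, and $[w]_\theta=[v]_{\theta_0}^{-1}[vw]_{\theta_0}$. This has the form $xy^{-1}$ with $x,y$ positive lifts of elements of $W$, which is the form of simple dual braids conjectured in \cite[Conjecture 8.7]{DG}. That form cannot be kept in infinite type (Example \ref{ex:free}).

\section{Coxeter quivers and noncrossing partitions}\label{sec:quivers}

\subsection{Representations in a fusion category}

Let $\cC$ be the Deligne product, over the finite labels $m\geq4$, of the complex Temperley--Lieb--Jones categories with $m-1$ simple objects. Let $\Lambda$ be its set of simple objects. They are self-dual, and $d_L>0$ denotes the Frobenius--Perron dimension of $L\in\Lambda$. Let $D_{ij}$ be $0$, $\mathbf 1$ or $\mathbf 1\oplus\mathbf 1$ if $m_{ij}$ is $2$, $3$ or $\infty$, and the generating object of the corresponding factor otherwise. It has dimension $b_{ij}$. If all labels lie in $\{2,3,\infty\}$, then $\cC$ is the category of vector spaces and can be ignored.

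Following \cite{Heng}, let $\cH$ be the category of families of objects $M_i\in\cC$ with maps $D_{ij}\otimes M_j\to M_i$ for $i<j$. Taking isotypic components identifies $\cH$ with the finite-dimensional representations of an acyclic quiver $Q$. Its vertices are the pairs $(i,L)$, and it has $\dim\Hom(L',D_{ij}\otimes L)$ arrows $(j,L)\to(i,L')$ for $i<j$. We call objects of $\cH$ modules, and put
\[
\ul M=\sum_{i,L}d_L\dim M_{(i,L)}\,\alpha_i\in V.
\]

The functors $-\otimes L$ on $\cH$ are exact and self-adjoint. On the real Grothendieck group, let $\rho M=\sum_Ld_L\,M\otimes L$ and $\chi=\dim\Hom-\dim\Ext^1$. With $\mu=\sum_Ld_L^2$ we have
\begin{equation}\label{eq:rho}
\rho^2=\mu\rho,\qquad \ul{\rho M}=\mu\ul M,\qquad \chi(\rho M,N)=\chi(M,\rho N)=E(\ul M,\ul N).
\end{equation}
On simple modules these follow from the fact that, in the fusion ring, an object multiplies $\sum_Ld_LL$ by its dimension.

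\subsection{Thick subcategories}

Let $\cD=D^b(\cH)$, and let $\Hom^\bullet$ denote morphisms of all degrees. Perpendicular categories $\cE^\perp$ and $\lp\cE$ are taken with respect to $\Hom^\bullet$. Since $\cH$ is hereditary, $\Ext^1$ is right exact. In particular the condition $\Ext^1(X,Y)=0$ passes to submodules of $X$ and quotients of $Y$.

We use the following standard facts \cite{Bru,GL,HR}, \cite[Appendix A]{HK16}. A thick subcategory of $\cD$ consists of the sums of shifts of the modules it contains, and these modules are closed under kernels, images, cokernels and extensions. Simple, projective and injective objects of a thick subcategory, and expressions such as $\Ext^1(\cE,Y)$ or $\Hom(\cE,Y)$, refer to this abelian category.

A thick subcategory $\cE$ is \emph{exceptional} if it is generated by a rigid module (one with no self-extensions), or equivalently by an exceptional sequence. Its modules then form the category of representations of a finite acyclic quiver. Its two perpendicular categories, in $\cD$ or in any exceptional subcategory containing $\cE$, are exceptional. Every $Y\in\cD$ sits in functorial triangles
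\[
Y'\to Y\to G_\cE Y,\qquad F_\cE Y\to Y\to Y''
\]
with $Y',Y''\in\cE$, $G_\cE Y\in\cE^\perp$ and $F_\cE Y\in\lp\cE$. The exact functors $F_\cE$ and $G_\cE$ have kernel $\cE$, and restrict to inverse equivalences between $\cE^\perp$ and $\lp\cE$. The triangles give, for any thick subcategory $\cV$,
\begin{gather}
\Hom^\bullet(F_\cE X,Y)\cong\Hom^\bullet(X,G_\cE Y),\label{eq:adj}\\
\thick(F_\cE\cV)=\thick(\cE,\cV)\cap\lp\cE,\qquad \thick(\cE,F_\cE\cV)=\thick(\cE,\cV).\label{eq:proj}
\end{gather}

\begin{lemma}\label{lem:bongartz}
If $X,Y$ are rigid modules and $\Ext^1(X,Y)=0$, then $\thick(X,Y)$ is exceptional.
\end{lemma}

\begin{proof}
Take Bongartz's universal extension $0\to X\to X'\to Y^r\to0$, for which $\Ext^1(Y,X')=0$. The hypotheses give $\Ext^1(X,X')=0=\Ext^1(X',Y)$. Hence $X'\oplus Y$ is a rigid generator.
\end{proof}

A thick subcategory is \emph{invariant} if it is preserved by all $-\otimes L$. Invariance is preserved by intersections, thick closures and perpendiculars. If $\cE$ is invariant and exceptional, then $F_\cE$ and $G_\cE$ commute with $-\otimes L$. A \emph{block} is a minimal nonzero invariant exceptional subcategory. A sequence of blocks is \emph{semiorthogonal} if $\Hom^\bullet(\cB_i,\cB_j)=0$ for $i<j$.

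\begin{lemma}\label{lem:blocks}
The simple objects of an invariant exceptional subcategory $\cW$ can be partitioned into sets $O_1,\dots,O_k$ which generate a semiorthogonal sequence of semisimple blocks. The vectors $\ul M$ for $M\in O_i$ are positive multiples of a single vector $\delta_i$ with $E(\delta_i,\delta_i)=1$. Moreover $E(\delta_i,\delta_j)=0\geq E(\delta_j,\delta_i)$ for $i<j$.
\end{lemma}

\begin{proof}
In the basis of simple objects of $\cW$, the matrix of $\rho/\mu$ is nonnegative and idempotent, with positive diagonal. If it has a triangular form $\left(\begin{smallmatrix}A&B\\0&C\end{smallmatrix}\right)$, then $AB+BC=B$, so $ABC=0$ and $B=0$. It is therefore a direct sum of strictly positive matrices, each of rank one by the Perron--Frobenius theorem. Let the $O_i$ be their index sets. By \eqref{eq:rho}, the vectors $\ul M$ with $M\in O_i$ are proportional.

Consider the Ext-quiver of $\cW$, which is acyclic. For $M\in O_i$, the equality $\chi(\rho M,M)=\chi(M,\rho M)$ shows that $M$ receives an arrow from $O_i$ if and only if it sends one to $O_i$. So there are no arrows within $O_i$. Hence $O_i$ generates a semisimple block, and $E(\ul M,\ul M)>0$.

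For $M\in O_i$ and $N\in O_j$ with $i\neq j$, the number $E(\ul M,\ul N)=\chi(M,\rho N)$ is nonpositive, and it is negative exactly when $M$ sends an arrow to $O_j$. Its sign depends only on $i$ and $j$. An oriented cycle among the $O_i$ would thus give an infinite path in the Ext-quiver. So the $O_i$ can be ordered as required.
\end{proof}

In particular every block $\cB$ is semisimple and has an associated vector, denoted $\beta(\cB)$.

\subsection{Stability}

For $\theta\in V^*$, a nonzero module $M$ is \emph{$\theta$-stable} if $\theta(\ul M)=0$ and $\theta(\ul N)>0$ for all submodules $0\neq N\neq M$ \cite{King}. For semistability one allows equality. Semistable modules are closed under extensions, and a nonzero map between stable modules is an isomorphism. The next lemma is a variant of Schofield's canonical stability condition \cite{Sch}.

\begin{lemma}\label{lem:theta}
For every invariant exceptional subcategory $\cW$, there is $\theta\in V^*$ for which all simple objects of $\cW$ are stable. If $\cW$ is a block, one can take $\theta=\omega_{\beta(\cW)}$.
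\end{lemma}

\begin{proof}
Let $P$ and $I$ be the sums of the indecomposable projective, respectively injective, objects of $\cW$. Put $\theta=E(-,\ul I)-E(\ul P,-)$. For a module $M\in\cW$, both terms equal the length of $\rho M$ in $\cW$, so $\theta(\ul M)=0$.

Let $M$ be simple in $\cW$ and $0\neq N\subsetneq M$. Since $\Ext^1(M,I\otimes L)=0$, we have $\Ext^1(N,I\otimes L)=0$. A map $P\otimes L\to M$ is zero or surjective, so $\Hom(P\otimes L,N)=0$. Hence
\[
\theta(\ul N)=\sum_Ld_L\big(\chi(N,I\otimes L)-\chi(P\otimes L,N)\big)\geq\dim\Hom(N,I)>0 .
\]
For a block, $P=I$.
\end{proof}

The same definitions apply to finite-dimensional modules over the preprojective algebra $\Pi$ of $Q$. These include the objects of $\cH$, with the reversed arrows acting by zero. The following is a folded form of one half of the correspondence in \cite{DST}. Its proof uses the reflection functors of \cite{BK,SY}, which we recall.

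\begin{lemma}\label{lem:shard}
Let $M$ be a $\theta$-stable $\Pi$-module with $(\ul M,\ul M)>0$. Then $\ul M$ is a positive multiple of a root $\beta\in\Phi^+$, and $\theta$ vanishes on no element of $\Inv(s_\beta)\setminus\{\beta\}$.
\end{lemma}

\begin{proof}
For a vertex $v$ of $Q$, let $\widetilde M_v$ be the sum of the spaces $M_w$ over all edges joining $v$ to a vertex $w$. The structure maps, with the usual signs, give
\[
M_v\xrightarrow{\ p\ }\widetilde M_v\xrightarrow{\ q\ }M_v .
\]
The relation at $v$ is $qp=0$, and the other relations involve $p$ and $q$ only through $pq$. Let $e_v$ be the basis vector at $v$, and $s_v$ the reflection of dimension vectors which replaces $\dim M_v$ by $\dim\widetilde M_v-\dim M_v$.

Suppose that $M$ is stable for a linear form $\zeta$ on dimension vectors, with $\zeta(e_v)\neq0$. We claim that there is a $\zeta\circ s_v$-stable module $M'$ of dimension vector $s_v\dim M$. By duality we may assume $\zeta(e_v)>0$. The simple module at $v$ is then not a quotient of $M$, so $q$ is surjective. Define $M'$ by replacing $M_v$ with $\ker q$, the map $p$ with the inclusion, and $q$ with $pq$. A submodule $N'\subset M'$ gives a submodule $N\subset M$, equal to $N'$ away from $v$, with $N_v=q(\widetilde N_v)$. Since $N'_v\subset\widetilde N_v\cap\ker q$, we have $\dim N'=s_v\dim N-ke_v$ with $k\geq0$. Therefore
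\[
\zeta(s_v\dim N')=\zeta(\dim N)+k\zeta(e_v)\geq0,
\]
with equality only for $N'=0$ or $M'$. This proves the claim.

We now use induction on the sum of the coordinates of $\ul M$, which takes finitely many values below any bound. Choose $i$ with $(\alpha_i,\ul M)>0$. If $\ul M$ is a multiple of $\alpha_i$, we are done, so assume it is not. By \eqref{eq:rho},
\begin{equation}\label{eq:fold}
(\alpha_i,\ul M)=\sum_Ld_L\big(2\dim M_{(i,L)}-\dim\widetilde M_{(i,L)}\big).
\end{equation}
If $\theta(\alpha_i)=0$, stability makes $p$ injective and $q$ surjective at each vertex $(i,L)$, and the sum is nonpositive. So $\theta(\alpha_i)\neq0$.

The vertices $(i,L)$ are pairwise nonadjacent, so we can apply the claim at each in turn. By \eqref{eq:fold} we obtain a $\theta\circ s_i$-stable module of class $s_i\ul M$. By induction this class is a positive multiple of a positive root $\beta'$, so $\ul M$ is a positive multiple of $\beta=s_i\beta'$. Finally,
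\[
\Inv(s_\beta)\subset\{\alpha_i,-s_\beta\alpha_i\}\cup s_i\Inv(s_{\beta'}).
\]
We have $\theta(s_\beta\alpha_i)=\theta(\alpha_i)\neq0$, and induction takes care of the remaining roots.
\end{proof}

\subsection{Noncrossing partitions as subcategories}

For trivial $\cC$ the following result is in \cite{IT,IS,HK16}.

\begin{prop}\label{prop:nc}
There is a poset isomorphism $u\mapsto\cW_u$ from $[1,c]$ to the invariant exceptional subcategories, with the following properties. We write $F_u,G_u$ for the functors attached to $\cW_u$.
\begin{enumerate}
\item For a reflection $t$, the category $\cW_t$ is a block and $\beta(\cW_t)$ is the root of $t$.
\item The product $uv$ is reduced and lies in $[1,c]$ if and only if $\cW_v\subset\cW_u^\perp$. In that case $\cW_{uv}=\thick(\cW_u,\cW_v)$, $F_{uv}\cong F_uF_v$ and $G_{uv}\cong G_vG_u$.
\item If $t\neq t'$ are reflections and $tt'\leq c$, then $\cW_{t'tt'}=G_{t'}\cW_t$ and $\cW_{tt't}=F_t\cW_{t'}$.
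\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas \ref{lem:theta} and \ref{lem:shard}, the vector $\beta$ of a block is a positive root. It determines the block. Indeed, if $M,M'$ are simple in two blocks with root $\beta$, then $\chi(\rho M,M')>0$. So some simple object of the first block has a nonzero map to $M'$. Both are $\omega_\beta$-stable, so the map is an isomorphism and the blocks coincide. We denote the block with root $\beta$ by $\cW_{s_\beta}$.

Call a semiorthogonal sequence of blocks \emph{complete} if it generates $\cD$. By \eqref{eq:rho} and Lemma \ref{lem:cox}, its reflections form a reduced factorization of $c$. Replacing adjacent terms $(\cB,\cB')$ by $(\cB',G_{\cB'}\cB)$ gives another complete sequence. Put $\beta'=\beta(\cB')$. For $M\in\cB$, the class of $G_{\cB'}M$ differs from $\ul M$ by a multiple of $\beta'$ and is killed by $E(\beta',-)$. As $E(\ul M,\beta')=0$, this class is $s_{\beta'}\ul M$. So this operation realizes one Hurwitz move, and $(F_\cB\cB',\cB)$ realizes the other. The simple modules give a complete sequence with reflections $s_1,\dots,s_n$. By Hurwitz transitivity, every reduced factorization of $c$ into reflections comes from a complete sequence.

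Given a reduced factorization $u=t_1\cdots t_k$, extend it to $c=t_1\cdots t_n$ and put
\[
\cW_u=\thick(\cW_{t_1},\dots,\cW_{t_k})=\lp\thick(\cW_{t_{k+1}},\dots,\cW_{t_n}).
\]
The two halves of the factorization can be chosen independently, so $\cW_u$ depends only on $u$. This map preserves the order, and $\cW_{u^{-1}c}=\cW_u^\perp$.

Conversely, let $\cW\subset\cW'$ be invariant and exceptional. By Lemma \ref{lem:blocks}, each of $\cW$, $\cW'\cap\cW^\perp$ and $\cW'^\perp$ is generated by a semiorthogonal sequence of blocks. Any three such sequences concatenate to a complete one. The product $u$ of the reflections in the first sequence therefore depends only on $\cW$. It satisfies $\cW_u=\cW$, and lies below the element attached to $\cW'$. This gives an order-preserving inverse. For (2), note that the first condition says $v\leq u^{-1}c$; the formulas for $F$ and $G$ follow from the defining triangles.
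\end{proof}

\section{Standard and dual presentations and the Digne--Gobet conjecture}\label{sec:iso}

Let $t\leq c$ be a reflection with root $\beta$. By Lemmas \ref{lem:theta} and \ref{lem:shard}, the form $\omega_\beta$ does not vanish on $\Inv(t)\setminus\{\beta\}$. We can therefore define
\begin{equation}\label{eq:lift}
\br t=[t]_\xi\in\B_W,
\end{equation}
where $\xi$ is any linear form which is positive on $\beta$ and has the signs of $\omega_\beta$ on the rest of $\Inv(t)$. A small perturbation of $\omega_\beta$ will do. Note that $\br s_i=\sigma_i$.

\begin{theorem}\label{thm:iso}
For every Coxeter system of finite rank and every Coxeter element $c$:
\begin{enumerate}
\item the map $\psi\colon\B_W\to\B_c^\vee$ is an isomorphism, and its inverse sends each reflection $t\leq c$ to $\br t$;
\item for each $u\in[1,c]$, the simple dual braid $\br u=\psi^{-1}(u)$ is a Mikado braid $[u]_\xi$ for some $\xi\in V^*$.
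\end{enumerate}
\end{theorem}

\begin{example}\label{ex:free}
Let $n=3$ with all labels infinite, so that $\B_W$ is free. The reflection $t=s_1s_2s_1s_3s_1s_2s_1\leq c$ has root $\beta=12\alpha_1+6\alpha_2+\alpha_3$. The values of $\omega_\beta$ on the seven roots of this word are $14,6,-2,0,2,-6,-14$. Thus
\[
\br t=\sigma_1\sigma_2\sigma_1^{-1}\sigma_3\sigma_1\sigma_2^{-1}\sigma_1^{-1},
\]
which is not a quotient of two positive braids.
\end{example}

We prove the theorem after two preparatory steps.

\subsection{A common stability condition}

Fix $u\in[1,c]$. Apply Lemma \ref{lem:blocks} to $\cW_u$, obtaining roots $\delta_1,\dots,\delta_k$. Put $r_i=s_{\delta_i}$, so that $u=r_1\cdots r_k$. Let $U$ be the span of the $\delta_i$, and $W_U$ the group generated by the reflections with root in $U$. Every reflection $t\leq u$ has its root in $U$.

\begin{prop}\label{prop:common}
We have $\Inv(r_i)\cap U=\{\delta_i\}$. Moreover, there is $\theta\in V^*$ vanishing on $U$ and on no root outside $U$ such that, for every reflection $t=s_\beta\leq u$ with $\beta\in\Phi^+$, the forms $\theta$ and $\omega_\beta$ have the same signs on $\Inv(t)\setminus U$.
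\end{prop}

\begin{proof}
The forms which make all simple objects of $\cW_u$ stable are an open subset of the annihilator of $U$, nonempty by Lemma \ref{lem:theta}. Since $\Phi$ is countable, we can choose such a form $\theta$ vanishing on no root outside $U$. Lemma \ref{lem:shard} gives the first assertion.

Let $M$ be simple in $\cW_t$. It is $\omega_\beta$-stable. It lies in $\cW_u$, so it is $\theta$-semistable. Hence it is $(\theta+\lambda\omega_\beta)$-stable for every $\lambda>0$. By Lemma \ref{lem:shard}, none of these forms vanishes on an element of $\Inv(t)\setminus\{\beta\}$. So $\theta$ and $\omega_\beta$ cannot have opposite signs there.
\end{proof}

Fix such a $\theta$. For $w\in W_U$ and $\eta\in V^*$ vanishing on no root, put
\[
\{w\}_\eta=[w]_{\theta+\varepsilon\eta}\qquad\text{for small }\varepsilon>0 .
\]
The group $W_U$ fixes $\theta$, so \eqref{eq:cocycle} gives $\{vw\}_\eta=\{v\}_\eta\{w\}_{\eta\circ v}$. For a reflection $t\leq u$ with root $\beta$, Proposition \ref{prop:common} gives
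\begin{equation}\label{eq:local}
\{t\}_\eta=\br t\quad\text{if $\eta(\beta)>0$ and $\eta$ has the signs of $\omega_\beta$ on }(\Inv(t)\cap U)\setminus\{\beta\}.
\end{equation}
For $t=r_i$ the second condition is empty. As $r_i^2=1$, we get $\{r_i\}_\eta=\br r_i^{\operatorname{sign}\eta(\delta_i)}$, and so
\begin{equation}\label{eq:word}
\{r_{i_1}\cdots r_{i_l}\}_\eta=\br r_{i_1}^{\epsilon_1}\cdots\br r_{i_l}^{\epsilon_l},\qquad
\epsilon_j=\operatorname{sign}\eta(r_{i_1}\cdots r_{i_{j-1}}\delta_{i_j}).
\end{equation}

\subsection{The dual braid relations}

\begin{prop}\label{prop:ranktwo}
If $\ell(u)=2$, then $\br t\,\br t'=\br r_1\br r_2$ for all reflections $t,t'$ with $tt'=u$.
\end{prop}

\begin{proof}
We use Dyer's description of the reflection subgroup attached to a plane \cite{Dy90}, \cite[Section 3]{Dy91}. The group $W_U$ is dihedral, and its two canonical generators are the $s_\delta$ with $\Inv(s_\delta)\cap U=\{\delta\}$. By Proposition \ref{prop:common} they are $r_1,r_2$. If $r_1r_2$ has order $m$, then $\kappa=-(\delta_1,\delta_2)$ equals $2\cos(\pi/m)$ for finite $m$, and $\kappa\geq2$ otherwise.

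If $m=2$, apply \eqref{eq:word} to $r_1r_2=r_2r_1$ with $\eta$ positive on $\delta_1,\delta_2$. Now let $m\geq3$. Define $t_j\in W_U$ and $x_j\in\B_W$, for $j\in\Z$, by
\[
t_0=r_2,\quad t_{j+1}t_j=r_1r_2,\qquad x_0=\br r_2,\quad x_{j+1}x_j=\br r_1\br r_2 .
\]
The factorizations of $u$ are the pairs $(t_{j+1},t_j)$, with $0\leq j<m$ if $m$ is finite. It suffices to show that $\br t_j=x_j$ for $1\leq j\leq m$ when $m$ is finite, and for all $j$ otherwise.

For $j\geq1$, the reflection $t_j$ is the alternating word $r_1r_2r_1\cdots$ with $2j-1$ letters. The braid $x_j$ is the same word in $\br r_1,\br r_2$, with the first $j$ exponents positive and the others negative. The successive roots $\beta_i$ of this word satisfy
\[
\beta_1=\delta_1,\qquad\beta_2=\kappa\delta_1+\delta_2,\qquad\beta_{i+1}=\kappa\beta_i-\beta_{i-1},
\]
and $\beta_j$ is the positive root of $t_j$ when $j\leq m$. Since $E(\delta_1,\delta_2)=0$, we have $\omega_{\delta_2}(\delta_1)=\kappa$. Hence $\omega_{\beta_j}(\beta_i)=\kappa\, q_{j-i}$, where
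\[
q_0=0,\qquad q_1=1,\qquad q_{l+1}=\kappa q_l-q_{l-1}.
\]
Here $q_l=-q_{-l}>0$ for $0<l<m$. Take for $\eta$ a small generic perturbation of $\omega_{\beta_j}$ with $\eta(\beta_j)>0$. Then $\{t_j\}_\eta$ equals $\br t_j$ by \eqref{eq:local}, and equals $x_j$ by \eqref{eq:word}.

If $m=\infty$, we must also treat $t_{1-j}=r_2r_1r_2\cdots$ with $2j-1$ letters. Exchanging $\delta_1$ and $\delta_2$ reverses the signs in the formula for $\omega$. So $\br t_{1-j}$ has $j-1$ negative exponents followed by $j$ positive ones, and this word is $x_{1-j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
By Proposition \ref{prop:ranktwo}, the product $\br t_1\cdots\br t_n$ attached to a reduced factorization of $c$ is unchanged by Hurwitz moves. So it always equals $\gamma$. For a reduced factorization $u=t_1\cdots t_k\leq c$, put $\br u=\br t_1\cdots\br t_k$. Appending a fixed factorization of $u^{-1}c$ shows that $\br u$ depends only on $u$. The elements $\br u$ satisfy the defining relations of $\B_c^\vee$, so they define a homomorphism $\B_c^\vee\to\B_W$. It sends $s_i$ to $\sigma_i$, so it is a left inverse of the surjection $\psi$. This proves (1).

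For (2), choose $\eta$ positive on $\delta_1,\dots,\delta_k$. Since $(\delta_i,\delta_j)\leq0$ for $i\neq j$, each root $r_1\cdots r_{j-1}\delta_j$ is a nonnegative combination of the $\delta_i$. By \eqref{eq:word}, $[u]_{\theta+\varepsilon\eta}=\br r_1\cdots\br r_k=\br u$.
\end{proof}

From now on we identify $\B_W$ with $\B_c^\vee$, and write $\br g$ for the image of $g\in\M_c$. For $u\leq w\leq c$, the defining relations show that $\br u^{-1}\br w$, $\br w\br u^{-1}$ and $\br w^{\pm1}\br u\br w^{\mp1}$ are simple dual braids attached to elements below $w$.

\section{Zigzag algebras and the action of dual braids}\label{sec:zigzag}

\subsection{The category $\cK$ and its baric structure}

The zigzag algebra $A$ of $Q$ has a basis consisting of an idempotent and a loop at each vertex, together with the arrows $a$ of $Q$ and their reverses $a^*$. The products $aa^*$ and $a^*a$ are the loops at their base vertices, and all other products of arrows and loops vanish. The algebra is graded by path length, with shift $\langle1\rangle$. It is also graded by orientation, with shift $\{1\}$: the $a$ have degree $0$, and the $a^*$ and the loops have degree $1$.

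Let $\cK$ be the bounded homotopy category of finitely generated bigraded projective $A$-modules, with indecomposable projectives $P_v$. An arrow $v\to w$ gives maps $P_v\to P_w\langle-1\rangle$ and $P_w\to P_v\langle-1\rangle\{-1\}$. In type ADE this is the category of \cite{LQ}. Since $A$ is a symmetric algebra,
\begin{equation}\label{eq:serre}
\Hom(X,Y)^*\cong\Hom(Y,X\langle-2\rangle\{-1\}).
\end{equation}

Let $\cK_k$ be the thick subcategory generated by the $P_v\langle l\rangle\{-k\}$ for all $v,l$, and define $\cK_{\geq k}$, $\cK_{\leq k}$ and $\cK_{[k,k']}$ similarly. We have $\Hom(\cK_k,\cK_l)=0$ unless $l\in\{k,k+1\}$. Sorting the terms of a complex by orientation degree gives triangles $X_{\geq k+1}\to X\to X_{\leq k}$ and exact slice functors $X\mapsto X_k\in\cK_k$. In particular $\cK_{\geq k+1}=\lp\cK_{\leq k}$ and $\cK_{\leq k}=\cK_{\geq k+1}^\perp$. This is the baric structure attached to $c$.

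The orientation degree zero part of $A$ is $\C Q/\mathrm{rad}^2$. By Koszul duality \cite{BGS,MOS}, $\cK_0$ is equivalent to the bounded derived category of graded representations of $Q$. The equivalence sends $P_v$ to the simple module at $v$, and $\langle1\rangle[1]$ to a grading shift. Forgetting the grading gives an exact functor $\phi\colon\cK_0\to\cD$ with
\begin{equation}\label{eq:phi}
\bigoplus_{l,l'}\Hom(X,Y\langle l\rangle[l'])\cong\Hom^\bullet(\phi X,\phi Y).
\end{equation}
We put $h_k(X)=\phi(X_k\{k\})$. This exact functor $\cK\to\cD$ vanishes on $X$ exactly when $X_k=0$.

\subsection{The braid group action}

Each $P_v$ defines a spherical twist of $\cK$ \cite{KS,HK01}. We let $\sigma_i$ act by the product of the commuting twists at the vertices $(i,L)$. The signs are chosen so that $\sigma_i^{-1}X$ is the cone of the evaluation map
\begin{equation}\label{eq:ev}
\bigoplus_L\HOM(P_{(i,L)},X)\otimes P_{(i,L)}\longrightarrow X,
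\end{equation}
where $\HOM$ includes all three shifts. Dually, $\sigma_iX$ is the fiber of the coevaluation map. We have $\sigma_iP_{(i,L)}\cong P_{(i,L)}\langle-2\rangle\{-1\}[-1]$.

For finite $m_{ij}$, the vertices over $i$ and $j$ form a disjoint union of diagrams of type $A_{m_{ij}-1}$. The braid relations follow from those for single twists by folding \cite{Cri}. Up to the choice of $\cC$, the resulting action of $\B_W$ is the unfolded form of the action in \cite{HL}. It commutes with all shifts.

\subsection{Reflection complexes and baric slices}

\begin{lemma}\label{lem:refl}
Let $t\leq c$ be a reflection. There are objects $C_{t,L}\in\cK_0$, for $L\in\Lambda$, whose images under $\phi$ are, up to shift, the distinct simple objects of $\cW_t$. For $Y\in\cK_0$:
\begin{enumerate}
\item $\br t^{-1}Y\in\cK_{[-1,0]}$ and $h_0(\br t^{-1}Y)\cong G_t\phi Y$. The object $h_{-1}(\br t^{-1}Y)$ lies in $\cW_t$, and vanishes if $\phi Y\in\lp\cW_t$.
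\item $\br tY\in\cK_{[0,1]}$ and $h_0(\br tY)\cong F_t\phi Y$. The object $h_1(\br tY)$ lies in $\cW_t$, and vanishes if $\phi Y\in\cW_t^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $t$ \emph{good} if $\br t=g\sigma_ig^{-1}$ for some $g$ and $i$ such that the objects $C_{t,L}=gP_{(i,L)}$ are as in the statement. Simple reflections are good.

If $t$ is good, then $\br t^{-1}Y$ is the cone of \eqref{eq:ev} with $C_{t,L}$ in place of $P_{(i,L)}$. The source of this map is $X'\oplus X''$, where $X'\in\cK_0$ and $X''\in\cK_{-1}$ are sums of shifts of the $C_{t,L}$. By \eqref{eq:phi}, the map $\phi X'\to\phi Y$ is evaluation for the semisimple category $\cW_t$, so its cone is $G_t\phi Y$. By \eqref{eq:serre}, the multiplicity spaces in $X''$ are dual to $\Hom^\bullet(\phi Y,\phi C_{t,L})$. This proves (1) for $t$, and (2) is dual.

Suppose that $t\neq t'$ are good and $tt'\leq c$. Then $\Hom^\bullet(\cW_t,\cW_{t'})=0$. So $\br t'^{-1}C_{t,L}$ and $\br tC_{t',L}$ lie in $\cK_0$, with images $G_{t'}\phi C_{t,L}$ and $F_t\phi C_{t',L}$. By Proposition \ref{prop:nc}(3) and Theorem \ref{thm:iso}, the reflections $t'tt'$ and $tt't$ are good. Hurwitz transitivity finishes the proof.
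\end{proof}

\begin{prop}\label{prop:slices}
Let $u\in[1,c]$.
\begin{enumerate}
\item If $X\in\cK_{\leq0}$, then $\br u^{-1}X\in\cK_{\leq0}$ and $h_0(\br u^{-1}X)\cong G_uh_0(X)$.
\item If $X\in\cK_{\geq0}$, then $\br uX\in\cK_{\geq0}$ and $h_0(\br uX)\cong F_uh_0(X)$.
\item $\gamma\cK_0=\cK_1$.
\end{enumerate}
\end{prop}

\begin{proof}
For a reflection, (1) and (2) follow by applying Lemma \ref{lem:refl} to the slices of $X$. The general case follows by Proposition \ref{prop:nc}(2).

For (3), choose a reduced factorization $c=t_1\cdots t_{n-1}s_i$. By descending induction on $j$ and Lemma \ref{lem:refl}(2), the object $\br t_j\cdots\br t_{n-1}P_{(i,L)}$ lies in $\cK_0$ and its image lies in $\cW_{t_j\cdots t_{n-1}s_i}$. Since $\sigma_i$ shifts $P_{(i,L)}$ into $\cK_1$, we get $\gamma P_{(i,L)}\in\cK_1$. A factorization starting with $s_i$ gives $\gamma^{-1}P_{(i,L)}\in\cK_{-1}$ in the same way.
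\end{proof}

Define a preorder on $\B_W$ by
\[
x\preceq y\iff y\cK_{\geq0}\subset x\cK_{\geq0}\iff x\cK_{\leq0}\subset y\cK_{\leq0}.
\]
The two conditions agree by taking perpendiculars and shifting. The preorder is invariant under left multiplication, and under right multiplication by $\gamma$. For $u\in[1,c]$ we have $1\preceq\br u\preceq\gamma$.

For $g=u_1\cdots u_m\in\M_c$, put
\[
\cV(g)=\thick(F_{u_1}\cdots F_{u_m}\cD),\qquad \Des(g)=\{Y\in\cD:G_{u_m}\cdots G_{u_1}Y=0\}.
\]
These invariant subcategories depend only on $g$, by Proposition \ref{prop:nc}(2). By \eqref{eq:adj}, $\Des(g)=\cV(g)^\perp$. For $u\in[1,c]$ we have $\cV(u)=\lp\cW_u$ and $\Des(u)=\cW_u$.

\begin{lemma}\label{lem:des}
If $u\in[1,c]$, $g\in\M_c$ and $\br u\preceq\br g$, then $\cW_u\subset\Des(g)$. In particular, for $u,v\in[1,c]$, the relation $\br u\preceq\br v$ implies $u\leq v$.
\end{lemma}

\begin{proof}
Let $C=C_{t,L}$ with $t\leq u$. Since $G_u\phi C=0$, we have $C\in\br u\cK_{\leq-1}\subset\br g\cK_{\leq-1}$. So $h_0(\br g^{-1}C)=0$, which means $\phi C\in\Des(g)$. These objects generate $\cW_u$.
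\end{proof}

\section{Homological interpretation of the dual word-length metric}\label{sec:metric}

For $g\in\B_W$, let $\cL_-(g)$ and $\cL_+(g)$ be the least nonnegative integers such that
\[
g\cK_0\subset\cK_{[-\cL_-(g),\,\cL_+(g)]},\qquad\text{that is,}\qquad \gamma^{-\cL_-(g)}\preceq g\preceq\gamma^{\cL_+(g)}.
\]
The \emph{baric length} is $\cL(g)=\cL_-(g)+\cL_+(g)$. Let $|g|_c$ be the word length of $g$ in the simple dual braids and their inverses.

\begin{theorem}\label{thm:metric}
For every Coxeter system of finite rank and every Coxeter element $c$, the following are equivalent:
\begin{enumerate}
\item $[1,c]$ is a lattice;
\item $\cL(g)=|g|_c$ for all $g\in\B_W$;
\item $\cL(g)=|g|_c$ for all $g\in\B_W$ with $\cL(g)\leq2$.
\end{enumerate}
When they hold, every shortest word for $g$ has exactly $\cL_+(g)$ positive and $\cL_-(g)$ negative letters, the action of $\B_W$ on $\cK$ is faithful, and
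\[
g\cK_{\geq0}\subset\cK_{\geq0}\iff g\in\M_c .
\]
\end{theorem}

The implication $(1)\Rightarrow(2)$ rests on the following statement.

\begin{prop}\label{prop:divide}
Suppose that $[1,c]$ is a lattice. If $g\in\M_c$, $v\in[1,c]$ and $\cW_v\subset\Des(g)$, then $v$ divides $g$.
\end{prop}

For infinite $W$, the category $\Des(g)$ need not be exceptional. We will show that if it is not, then either it has a nonzero projective object, or it is the intersection of the categories attached to two simpler elements.

\subsection{Anchors}

An \emph{anchor} of a thick subcategory $\cV$ is a nonzero module $P\in\cV^\perp$ which embeds in a module of $\cV$. An anchor satisfies $\Ext^1(P,\cV^\perp)=0$; in particular it is rigid.

For a module $M$, write $M^+=\bigoplus_LM\otimes L$, so that $\thick(M^+)$ is invariant. If $\cV$ is invariant and $P$ is an anchor, then $P^+$ is an anchor. By Lemma \ref{lem:bongartz},
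\begin{equation}\label{eq:anchor}
\thick(P^+,\cW_v)\text{ is invariant and exceptional whenever }\cW_v\subset\cV^\perp .
\end{equation}

In the next two lemmas, $\cE$ is an invariant exceptional subcategory with injective cogenerator $I$, the thick subcategory $\cV$ is invariant, and $\cZ=\thick(\cE,\cV)$.

\begin{lemma}\label{lem:inj}
If $\cZ\cap\lp\cE$ has no anchor, then $\Ext^1(\cZ,I)=0$.
\end{lemma}

\begin{proof}
Let $Z\in\cZ$ be a module. The triangle $F_\cE Z\to Z\to Z''$ embeds $H^{-1}(Z'')\in\cE$ in $H^0(F_\cE Z)\in\cZ\cap\lp\cE$. As there is no anchor, $H^{-1}(Z'')=0$. Therefore
\[
\Ext^1(Z,I)\cong\Hom(Z'',I[1])\cong\Ext^1(H^0(Z''),I)=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:absorb}
Suppose that $\Ext^1(\cZ,I)=0$, and that $\cZ^\perp$ contains no nonzero invariant exceptional subcategory. Then an anchor $P$ of $\cV$ of minimal dimension lies in $\cZ$.
\end{lemma}

\begin{proof}
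Let $R\subset I$ be the sum of the images of all maps from modules of $\cV$. It is the image of a single map $X_0\to I$ with $X_0\in\cV$. The kernel $N$ and the cokernel $I'=I/R$ of this map lie in $\cZ$, as does $R$. Also $\Ext^1(\cZ,I')=0$.

We check that $\Hom(\cV,I')=0$. A map $f\colon X\to I'$ with $X\in\cV$ pulls $I$ back to an extension of $X$ by $R$. This lifts to an extension $X_1\in\cV$ of $X$ by $X_0$, with a map $X_1\to I$ covering $f$. Its image lies in $R$, so $f=0$. Hence $\cI=\thick(I'^+)$ lies in $\cZ\cap\cV^\perp$. It is exceptional, because $\Ext^1(\cZ,I'^+)=0$.

Suppose that $\Hom(\cZ,P)=0$, and hence $\Hom(\cZ,P^+)=0$. By \eqref{eq:anchor}, the category $\thick(P^+,\cI)$ is invariant and exceptional, and it lies in $\cV^\perp$. It also lies in $R^\perp$. Indeed, $R$ is a quotient of $X_0$, so it has no nonzero map to $P^+$ or $I'^+$. Further, $\Ext^1(R,I'^+)=0$, and $\Ext^1(R,P^+)$ is a quotient of $\Hom(N,P^+)=0$. Consequently $\thick(P^+,\cI)\cap\cI^\perp$ is right perpendicular to $\cV$, $R$ and $I'$, and so lies in $\cZ^\perp$. It is invariant and exceptional, and it is nonzero since $P\notin\cZ$. This contradicts the hypothesis.

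So the sum $P_0\subset P$ of the images of all maps from modules of $\cZ$ is nonzero. Choose a surjection $f\colon Z\to P_0$ with $Z\in\cZ$. For a module $X\in\cV$, any class in $\Ext^1(X,P_0)$ lifts to an extension $Z_1\in\cZ$ of $X$ by $Z$. Since $\Ext^1(X,P)=0$, the map $f$ extends to $Z_1\to P$. The image lies in $P_0$, so the class is zero. Thus $P_0$ is an anchor, and $P_0=P$ by minimality. Now $P$ is the image of a map from $Z$ to a module of $\cV$, so $P\in\cZ$.
\end{proof}

\subsection{The dual positive monoid}

\begin{proof}[Proof of Proposition \ref{prop:divide}]
We use lexicographic induction on $(m(g),\ell(g))$. The case $m(g)\leq1$ is Proposition \ref{prop:nc}. Let $g=u_1\cdots u_m$ be the greedy form, with $m\geq2$. Put
\[
g_i=u_{i+1}\cdots u_m,\quad \cV_i=\cV(g_i)\quad(0\leq i<m),\qquad \cZ_i=\thick(\cW_{u_i},\cV_i)\quad(1\leq i<m).
\]
By \eqref{eq:proj}, $\cV_{i-1}=\cZ_i\cap\lp\cW_{u_i}$ and $\cZ_i=\thick(\cW_{u_i},\cV_{i-1})$. We first note that
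\begin{equation}\label{eq:greedy}
\cZ_i^\perp\text{ contains no nonzero invariant exceptional subcategory.}
\end{equation}
Indeed, let $\cW_w\subset\cZ_i^\perp=\cW_{u_i}^\perp\cap\Des(g_i)$. Then $u_iw\leq c$ is reduced, and $w$ divides $g_i$ by induction. Greediness forces $w=1$.

Let $J=\{w\in[1,c]:\cW_w\subset\Des(g)\}$. It contains $u_1$ and $v$. If $u_1\leq w\in J$, then $\cW_w\cap\cW_{u_1}^\perp\subset\cZ_1^\perp$, so $w=u_1$. Thus $u_1$ is maximal in $J$. There are three cases.

\emph{Case 1: $\cV_0$ is exceptional.} Then $\Des(g)$ is exceptional, so $J$ has a greatest element. This must be $u_1$, and $v\leq u_1$.

\emph{Case 2: $\cV_0$ has an anchor $P$.} By \eqref{eq:anchor}, $\thick(P^+)=\cW_p$ for some $p\neq1$. By \eqref{eq:anchor} and the maximality of $u_1$, we have $p\leq u_1$. Write $g=pg'$. Again by \eqref{eq:anchor}, $\thick(\cW_p,\cW_v)=\cW_{pv'}$ for a reduced product $pv'\in J$. Since $G_p$ is the identity on $\cW_p^\perp$,
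\[
\cW_{v'}\subset\Des(g)\cap\cW_p^\perp\subset\Des(g').
\]
By induction $v'$ divides $g'$. So $v\leq pv'$ divides $g$.

\emph{Case 3: neither holds.} The category $\cV_{m-1}$ is exceptional. So there is a least $i$, with $1\leq i<m$, such that $\cV_i$ is exceptional or has an anchor. Let $I$ be an injective cogenerator of $\cW_{u_i}$. Since $\cV_{i-1}$ has no anchor, Lemma \ref{lem:inj} gives $\Ext^1(\cZ_i,I)=0$. If $\cV_i$ were exceptional, then $\cZ_i$ would be exceptional by Lemma \ref{lem:bongartz}, and so would $\cV_{i-1}$. Hence $\cV_i$ has an anchor. By \eqref{eq:greedy} and Lemma \ref{lem:absorb}, it has an anchor $P\in\cZ_i$.

Write $\thick(P^+)=\cW_p$, so that $p\neq1$ and $\cW_p\subset\cZ_i\cap\Des(g_i)$. By induction $g_i=pg'$ for some $g'\in\M_c$. By \eqref{eq:proj}, $\thick(\cW_p,\cV_i)=\thick(\cW_p,\cV(g'))$. Therefore
\[
\cZ_i=\thick(\cW_{u_i},\cW_p,\cV(g')).
\]
As $\Ext^1(P^+,I)=0$, the category $\thick(\cW_{u_i},\cW_p)$ is exceptional. So $\thick(F_{u_i}\cW_p)$ is invariant and exceptional, and it equals $\lp\cW_x=\cV(x)$ for some $x\in[1,c]$. Applying $F_{u_i}$ to $\cZ_i$ gives $\cV_{i-1}=\thick(\cV(x),\cV(u_ig'))$. Apply $F_{u_1}\cdots F_{u_{i-1}}$ and take perpendiculars to get
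\[
\Des(g)=\Des(f)\cap\Des(f'),\qquad f=u_1\cdots u_{i-1}x,\quad f'=u_1\cdots u_ig' .
\]
Here $m(f)\leq i<m$, while $m(f')\leq m$ and $\ell(f')<\ell(g)$. By induction both $u_1$ and $v$ divide $f$ and $f'$. So does their join $u_1\vee v$, which therefore lies in $J$. By maximality, $v\leq u_1$.
\end{proof}

\subsection{General braids}

\begin{proof}[Proof of Theorem \ref{thm:metric}, assuming (1)]
Elements of $\M_c$ preserve $\cK_{\geq0}$ by Proposition \ref{prop:slices}. Conversely, let $1\preceq g$, and write $g=\br x^{-1}\br y$ with $x,y\in\M_c$ having no nontrivial common divisor. If a reflection $t$ divides $x$, then $\br t\preceq\br x\preceq\br y$. By Lemma \ref{lem:des} and Proposition \ref{prop:divide}, $t$ divides $y$, which is impossible. So $x=1$ and $g\in\M_c$. If $g$ acts trivially, then $g$ and $g^{-1}$ both lie in $\M_c$, so $g=1$.

We have $\br u\cK_0\subset\cK_{[0,1]}$ and $\br u^{-1}\cK_0\subset\cK_{[-1,0]}$. Hence any word for a braid $g$ has at least $l=\cL_+(g)$ positive letters and at least $k=\cL_-(g)$ negative letters. On the other hand $1\preceq\gamma^kg\preceq\gamma^{k+l}$. By the first paragraph, $\gamma^kg$ is a divisor of $c^{k+l}$ in $\M_c$. So
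\[
g=\gamma^{-k}\br u_1\cdots\br u_{k+l}\qquad\text{with }u_j\in[1,c].
\]
Each $\gamma^{-1}\br u_j$ is the inverse of a simple dual braid, and conjugation by $\gamma$ permutes the simple dual braids. Distributing $\gamma^{-k}$ over the first $k$ factors gives a word with $k$ negative and $l$ positive letters. This proves (2) and the remaining assertions.
\end{proof}

\subsection{Necessity of the lattice property}

Since (2) clearly implies (3), one implication remains.

\begin{proof}[Proof of Theorem \ref{thm:metric}, $(3)\Rightarrow(1)$]
We begin with a consequence of (3):
\begin{equation}\label{eq:short}
\text{if $1\preceq g\preceq\gamma^k$ with $k\in\{1,2\}$, then $g$ is a product of $k$ simple dual braids.}
\end{equation}
Trivial factors are allowed. By (3), $g$ is a word with at most $k$ letters, and we must remove the negative ones. If $g=\br u^{-1}\br v$, then $u\leq v$ by Lemma \ref{lem:des}, so $g$ is simple. The case $g=\br u\br v^{-1}=(\gamma\br u^{-1})^{-1}(\gamma\br v^{-1})$ reduces to this one. If $g=(\br u\br v)^{-1}$, then $\br u\preceq\br u\br v\preceq1$, so $u=1$ and then $v=1$. This proves \eqref{eq:short}.

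\emph{A configuration with no middle element.} Suppose that $[1,c]$ is not a lattice, and take $w\leq c$ of minimal length such that $[1,w]$ is not a lattice. A bounded poset of finite height is a lattice if any two elements covering a common element have a join \cite[Lemma 2.1]{BEZ}. All proper subintervals of $[1,w]$ are lattices, so there are reflections $a\neq a'$ with two distinct minimal upper bounds $v,v'$ in $[1,w]$. Choose coatoms $y\geq v$ and $y'\geq v'$ of $[1,w]$. Then
\begin{equation}\label{eq:bowtie}
\text{there is no $u$ with }a,a'\leq u\leq y,y'.
\end{equation}
Otherwise $v\leq u$ in the lattice $[1,y]$, and $v,v'$ would both be the join of $a,a'$ in the lattice $[1,y']$. In particular $y\neq y'$. Write $w=by=b'y'$ with reflections $b\neq b'$. The products $ba$, $ba'$, $b'a$, $b'a'$ are reduced and lie below $w$.

\emph{A braid of baric length at most two.} Put
\[
x=\br b^{-1}\br a,\qquad x'=\br b'^{-1}\br a',\qquad g=x^{-1}x'\br w .
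\]
Then
\begin{equation}\label{eq:three}
g=(\br a^{-1}\br b\br a)\cdot\big((\br b'\br a)^{-1}\br w\big)\cdot(\br w^{-1}\br a'\br w)
\end{equation}
is a product of simple dual braids below $w$. By symmetry so is $g'=x'^{-1}x\br w$, and hence so is $\br w^{-1}g'\br w=g^{-1}\br w^2$. Thus $1\preceq g\preceq\br w^2\preceq\gamma^2$. By \eqref{eq:short}, $g=\br v_1\br v_2$ with $v_1,v_2\in[1,c]$.

We claim that $v_1,v_2\leq w$. Let $C=C_{t,L}$. By Proposition \ref{prop:slices}, $h_0(g^{-1}C)=0$ if $t\leq v_1$, and $h_0(gC)=0$ if $t\leq v_2$. Computed from \eqref{eq:three} instead, both slices are isomorphic to $\phi C$ in the quotient $\cD/\cW_w$. So $\phi C\in\cW_w$ in either case, which proves the claim.

\emph{The midpoint.} Put $z=x\br v_1=x'\br w\br v_2^{-1}$. By the claim,
\[
x\preceq z\preceq x\br w,\qquad x'\preceq z\preceq x'\br w .
\]
In particular $\br b^{-1},\br b'^{-1}\preceq z$. For $X\in\cK_{\geq0}$, Lemma \ref{lem:refl} gives $zX\in\cK_{\geq-1}$ and $h_{-1}(zX)\in\cW_b\cap\cW_{b'}=0$. So $1\preceq z$.

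Next, $x\preceq\br a$ because $\br a^{-1}\br b\br a$ is simple. So $z\preceq\br a\gamma$, and likewise $z\preceq\br a'\gamma$. For $X\in\cK_{\leq0}$ we get $zX\in\cK_{\leq2}$ and $h_2(zX)\in\cW_a\cap\cW_{a'}=0$. So $z\preceq\gamma$. By \eqref{eq:short}, $z=\br u$ for some $u\in[1,c]$.

From $x\preceq\br u$ we get $\br a\preceq\br b\br u$, so $G_uG_b\cW_a=0$ by Lemma \ref{lem:des}. Since $\cW_a\subset\cW_b^\perp$, this says $a\leq u$.

Finally put $d=aba$, so that $\br u\preceq x\br w=\br a\cdot(\br d^{-1}\br w)$. Lemma \ref{lem:des} gives $G_a\cW_u\subset\cW_w\cap\cW_d^\perp$. As $\cW_a\subset\cW_w$, it follows that $\cW_u\subset\cW_w$. By Proposition \ref{prop:nc}(3), $\cW_b=F_a\cW_d$, so \eqref{eq:adj} gives $\cW_u\subset\cW_b^\perp$. Hence $\cW_u\subset\cW_w\cap\cW_b^\perp=\cW_y$, and $u\leq y$.

The same arguments with $x'$ give $a'\leq u\leq y'$, contradicting \eqref{eq:bowtie}.
\end{proof}

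We end by combining Theorem \ref{thm:metric} with the known results on the lattice property \cite{Bes03,Bes06,Dig06,Dig12,McC,DPS}.

\begin{corollary}\label{cor:types}
The baric length equals the dual word length, and $\B_W$ acts faithfully on $\cK$, in each of the following cases:
\begin{itemize}
\item $W$ is finite, has rank three, or has all labels infinite;
\item $W$ has type $\widetilde C_n$ or $\widetilde G_2$;
\item $W$ has type $\widetilde A_n$, and $c$ is the product of the generators in cyclic order.
\end{itemize}
In types $\widetilde B_n$ $(n\geq3)$, $\widetilde D_n$, $\widetilde E_n$ and $\widetilde F_4$, for every Coxeter element there is a braid $g$ with $\cL(g)\leq2$ and $\cL(g)<|g|_c$.
\end{corollary}

\end{document}
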